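\documentclass[10pt,twoside]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\Hy}{{\bf H}}
\newcommand{\mf}{\mathfrak}
\newcommand{\bs}{\backslash}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1}: #2\par\nopagebreak}

\newenvironment{Pf}{\medskip \noindent {\bf Proof: }}{\hfill $\diamondsuit$ \medskip}

\begin{document}

\title{Compact Lorentz manifolds with arbitrary local symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The universal cover of a compact pseudo-Riemannian manifold $M$ can have a large isometry group even when $M$ has few isometries. The orbits of the identity component then cut $M$ into locally homogeneous pieces, and two questions arise. Are the pieces closed? Do they fit together into a bundle? This paper answers both questions for Lorentz metrics. For real-analytic metrics the pieces are always closed, and they form an orbibundle whenever $M$ is aspherical. For smooth metrics both statements fail.

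\begin{defn}
The \emph{warped product} $N\times_h L$ is $N\times L$ with the metric $h^2g_N+g_L$, where $h$ is a positive function on $L$. An \emph{orbibundle} $P\to M\to Q$ is a map to a good orbifold $Q$ which, over each small chart $\widetilde U/\Lambda$, has the form $(P\times\widetilde U)/\Lambda\to\widetilde U/\Lambda$, with the finite group $\Lambda$ acting freely on $P\times\widetilde U$.
\end{defn}

\subsection{Riemannian case}

A Riemannian isometry group acts properly, so its orbits are closed. Farb and Weinberger \cite{FW} proved that on a compact aspherical Riemannian manifold the pieces are the fibers of an orbibundle, with no assumption on the group. Van Limbeek \cite{vL} has studied manifolds that are not aspherical.

\subsection{Lorentz case}

A Lorentz isometry group need not act properly. Gromov's theory \cite{Gr} gives one closed orbit of local isometries on a compact real-analytic manifold, but allows other orbits to accumulate on it. Melnick obtained the following analogue of the theorem of Farb and Weinberger.

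\begin{thm}[Melnick \cite{Me}]
\label{melnick}
Let $M$ be a compact, aspherical, real-analytic, complete Lorentz manifold with universal cover $X$, and suppose that $Isom^0(X)$ is semisimple. Then $M$ is an orbibundle with aspherical, locally homogeneous fibers over a good aspherical orbifold. Either $Isom^0(X)$ acts properly, or $X\cong\widetilde{AdS}^k\times_hL$ with $k\geq 3$.
\end{thm}

She also splits the metric further in each case, and asks when a dense orbit of local isometries forces local homogeneity. Dumitrescu \cite{Du} settled that question for compact real-analytic Lorentz $3$-manifolds. Other work treats the isometry group of $M$ itself \cite{Z1,Z2,Fr1,Fr2}, or particular geometries such as plane waves \cite{HKMZ} and locally symmetric spaces \cite{AH}. We know of no extension of Theorem \ref{melnick} in arbitrary dimension.

Our main result removes both semisimplicity and completeness. Asphericity is needed only for the bundle structure.

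\begin{thm}
\label{mainthm}
Let $M$ be a compact, connected, real-analytic Lorentz manifold with universal cover $X$. Let $G=Isom(X)$, let $\Gamma$ be the group of deck transformations, and let $\Gamma_0=\Gamma\cap G^0$.

{\bf (1) Closed orbits.} The group $\Gamma_0$ acts cocompactly on every $G^0$-orbit. The space $G^0\bs X$ is Hausdorff, $\Gamma/\Gamma_0$ acts on it properly discontinuously, and $G^0\Gamma$ has finite index in $G$.

{\bf (2) Orbibundle.} If $M$ is aspherical, then $G^0\bs X$ is a contractible manifold, and $M$ is an orbibundle
$$P\to M\to Q$$
over the good aspherical orbifold $Q=(\Gamma/\Gamma_0)\bs(G^0\bs X)$. Each $\Gamma_0\bs G^0x$ is compact, aspherical, locally homogeneous, and diffeomorphic to $P$.

{\bf (3) Stabilizers.} Each stabilizer $G_x$ has a connected, cocompact, normal subgroup $H_x$, varying continuously with $x$, such that precisely one of the following holds.

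{\bf A.} The groups $H_x$ are trivial, and $G$ acts properly.

{\bf B.} $H_x=SO^0(E_x)$ for a $G$-invariant field $E$ of Lorentzian $k$-planes, $k\geq2$. If $k\geq3$, then $X\cong N\times_hL$, where $TN=E$, the factor $N$ is complete of constant curvature, and $L$ is complete and Riemannian.

{\bf C.} There is a complete, nowhere zero, null Killing field $V$ such that $G$ normalizes $\R V$, and $H_x$ is a nontrivial group of null rotations about $V(x)$.
\end{thm}

\begin{cor}
\label{semisimple}
If $G^0$ is semisimple, then either $G$ acts properly on $X$, or $M$ is complete.
\end{cor}

The proper case of \cite{Me} uses only properness, so her splitting arguments also apply without the hypothesis of completeness. The next corollary answers her question for complete manifolds of any dimension and topology.

\begin{cor}
\label{dense}
On a compact, connected, complete, real-analytic Lorentz manifold, every orbit of the pseudogroup of local isometries is closed. If one orbit is dense, then the manifold is locally homogeneous.
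\end{cor}

The two remaining hypotheses of Theorem \ref{mainthm} (2) cannot be dropped. For asphericity, take the product of a flat Lorentz torus with a sphere of revolution that is not round; its orbits have two different dimensions. For analyticity we prove the following.

\begin{thm}
\label{smooth}
There is a compact, aspherical, complete, $C^\infty$ Lorentz $5$-manifold $M$ in which some orbits of $Isom^0(\widetilde M)$ have nonclosed image.
\end{thm}

The group in this example is not semisimple. We do not know whether analyticity can be dropped when $G^0$ is semisimple.

\medskip
{\bf Proof Outline} for Theorem \ref{mainthm}:

\begin{itemize}
\item The goal is a continuous family $H_x$ with every $\Gamma\bs G/H_x$ compact. If $G$ is not proper, a volume argument shows that every point has noncompact local isotropy (Section \ref{section.volume}).

\item If the isotropy contains a boost somewhere, we show that the relevant Killing fields are complete. A comparison of volumes then shows that the isotropy cannot degenerate (Section \ref{section.reductive}).

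\item Otherwise we construct the null Killing field $V$. A syndetic hull forces the groups of null rotations to have constant dimension (Section \ref{section.parabolic}).

\item The family $H_x$ replaces properness in the slice theorem, and an argument by cohomological dimension, as in \cite{FW} and \cite{Me}, gives the orbibundle (Sections \ref{section.closed}, \ref{section.orbibundle}).
\end{itemize}

\section{Notation}

Outside Section \ref{section.smooth}, the symbols $M,X,G,\Gamma,\Gamma_0$ are as in Theorem \ref{mainthm}, and $n=\dim M$. The Lie algebra of all Killing fields of $X$ is $\mf k$. The complete ones form the Lie algebra $\mf g$ of $G$. The values at $x$ of a subspace $\mf r\subseteq\mf k$ form $\mf r\cdot x$. The fields vanishing at $x$ form $\mf k_x$, which we identify through $Y\mapsto\nabla Y(x)$ with a subalgebra of $\mf{so}(T_xX)=\Lambda^2T_xX$. For distinct null lines $\ell,\ell'$, the nonzero elements of $\ell\wedge\ell'$ and their exponentials are \emph{boosts}. Elements of $\ell\wedge\ell^\perp$ and their exponentials are \emph{null rotations about $\ell$}.

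The timelike lines in $T_xX$ form a hyperbolic space $\Hy_x$, whose boundary consists of the null lines. Each $T\in\Hy_x$, represented by a unit vector, gives a Euclidean norm $|v|_T^2=\langle v,v\rangle+2\langle v,T\rangle^2$. Fix a smooth $\Gamma$-invariant field $T^0$ of timelike lines, and let $\sigma$ be the resulting Riemannian metric. Unlabelled norms, lengths and distances refer to $\sigma$.

For $H\subseteq O(T_xX)$, a set of local isometries defined at $x$ is \emph{bounded modulo $H$} if there is a constant $c$ such that each $g$ in the set has $\|g_{*x}h\|\leq c$ for some $h\in H$.

\section{Background and Terminology}

\subsection{Local isometries}

The isometry group of a connected Lorentz manifold acts properly on its bundle of Lorentz frames. Hence a sequence $g_j$ is bounded in $G$ as soon as $x_j$, $g_jx_j$ and $\|(g_j)_{*x_j}\|$ are bounded for some points $x_j$. In particular, for a closed subgroup $H\subseteq G_x$, the quotient $\Gamma\bs G/H$ is compact if and only if $G$ is bounded modulo $H$. Also, $G$ acts properly on $X$ if and only if $\Gamma\bs G$ is compact.

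Let $\Rm$ be the curvature tensor. The following is due to Nomizu \cite{No} and Gromov (\cite{Gr} 1.7, 3.4); see also \cite{Me2}.

\begin{thm}
\label{gromov}
Every Killing field on a connected open subset of $X$ extends to $X$. There is an integer $r$ such that any linear isometry $T_xX\to T_yX$ matching the tensors $\nabla^i\Rm$, $i\leq r$, is the derivative of a local isometry. The orbits of the pseudogroup of local isometries are submanifolds.
\end{thm}

Thus the germs of isometries fixing $x$ form an algebraic subgroup $I_x\subseteq O(T_xX)$ with Lie algebra $\mf k_x$. If $I_x$ is noncompact, then $\mf k_x$ contains a boost or a nonzero null rotation. Normalizing these and passing to limits shows that the set of $x$ with $I_x$ noncompact is closed.

Let $\kappa(\hat x)$ be the list of components of $\nabla^i\Rm$, $i\leq r$, in a frame $\hat x$. If $g$ is a local isometry and $g_*\hat x=\hat yp$ with $p\in O(1,n-1)$, then $\kappa(\hat y)=p\,\kappa(\hat x)$. An orbit of a real algebraic group, or of its identity component, is locally closed and homeomorphic to the corresponding coset space. Its boundary consists of orbits of smaller dimension. Applied to the orbit of $\kappa(\hat x)$, this gives the next lemma.

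\begin{lmm}
\label{return}
If $g_j\in G$ and $g_jx\to x$, then $(g_j)$ is bounded modulo $I_x$.
\end{lmm}

\subsection{Warped products}

\begin{thm}[Ponge and Reckziegel \cite{PR}]
\label{warped}
Let a pseudo-Riemannian manifold have two complementary orthogonal foliations. Suppose that the first is totally geodesic and the second is umbilic, with mean curvature vector parallel in the normal bundle of each leaf. Then the manifold is locally a warped product $N\times_hL$, with $L$ a leaf of the first foliation. This holds globally if the manifold is simply connected and the leaves of the first foliation are complete.
\end{thm}

\subsection{Solvable groups}

\begin{thm}[Auslander; see \cite{Ra} 8.24]
\label{auslander}
Let $\Gamma$ be a discrete subgroup of a Lie group, and $N$ a closed, connected, solvable, normal subgroup. Then the identity component of $\overline{\Gamma N}$ is solvable.
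\end{thm}

\begin{thm}[Witte \cite{Wi}]
\label{witte}
Let $\Delta$ be a closed subgroup of a connected, simply connected, solvable Lie group $S$. Suppose that the Zariski closure of $\Ad\,\Delta$ contains a maximal compact torus of the Zariski closure of $\Ad\,S$. Then $\Delta$ has a \emph{syndetic hull}: a closed connected subgroup $L\supseteq\Delta$ with $\Delta\bs L$ compact.
\end{thm}

Recall that such an $S$ has no nontrivial compact subgroup, and that its connected subgroups are closed and simply connected.

\section{Examples}

\subsection{An incomplete manifold with nonproper isometry group}
\label{section.incomplete}

Let $A\in SL_2(\Z)$ have eigenvalues $e^{\pm\rho}\neq1$, and let $W_\pm$ be the eigenspaces of $A\otimes1$ on $\R^6=\R^2\otimes\R^3$. Put a flat Lorentz metric $\eta_-$ on $W_-$ and a Euclidean metric $\eta_+$ on $W_+$. The metric $e^{2r}\eta_-+dr^2+e^{-2r}\eta_+$ descends to the mapping torus of $A\otimes1$ on $\R^6/\Z^6$. The stabilizers in $G$ contain $SO^0(1,2)$. For a unit timelike $e\in W_-$, the curve $t\mapsto(-e/t,\log t,0)$ is an incomplete geodesic. So completeness does not follow from nonproperness, and $\Gamma$ may rescale the factor $N$ in case {\bf B}.

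\subsection{A smooth manifold with nonclosed orbits}
\label{section.smooth}

Here we prove Theorem \ref{smooth}. The construction is related to the parabolic torus bundles of \cite{Fr1}. Choose smooth $1$-periodic functions $b$ and $\chi$ with the following properties. The function $b$ equals $0$ near $[0,\frac18]$ and $1$ near $[\frac12,\frac58]$. The function $\chi$ is nonzero exactly on $(0,\frac18)\cup(\frac12,\frac58)$ modulo $\Z$. On $X=\R^5$ take the metric
$$2\,du\,dv+a_u+\chi(u)\cos(2\pi y)\,du^2,\qquad a_u=dx^2+(dy-b'(u)\,dx)^2+ds^2.$$
It is invariant under integer translations in $u,x,y$ and half-integer translations in $v$. Since $b$ is an integer on the support of $\chi$, it is also invariant under
$$\gamma(u,v,x,y,s)=(u,\ v-x-u/2,\ x+u,\ y+b(u),\ s+1).$$
The map $\gamma$ normalizes those translations, and together they generate a group $\Gamma$. The quotient $M$ is a $4$-torus bundle over a circle. Along a geodesic, $u$ is affine, the momentum $a_u\dot z$ of $z=(x,y,s)$ has bounded derivative, and $v$ is found by integration. So $M$ is complete.

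We claim that every Killing field $Y$ annihilates $u$ and $y$. Near the slab $0\leq u\leq\frac18$, the Ricci tensor is $2\pi^2\chi(u)\cos(2\pi y)\,du^2$. Where it is nonzero, the Killing field $[Y,\partial_v]$ must be proportional to $\partial_v$. Therefore $[Y,\partial_v]=\alpha\partial_v$ on all of $X$ for a constant $\alpha$, and $Yu$ is an affine function of $u$ with slope $\alpha$. The field $Y$ is tangent to the hyperplanes $u=0$ and $u=\frac18$, which bound the interior of the Ricci-flat locus. Hence $Yu=0$ and $\alpha=0$.

Write $Y=\xi+\psi\,\partial_v$, where $\xi$ is tangent to the $z$-directions, and $\xi,\psi$ are independent of $v$. The Killing equations say that $\xi$ is Killing for each flat metric $a_u$, and that
$$\partial_u\xi=-a_u^{-1}d_z\psi,\qquad \partial_u\psi=\pi\chi(u)\,\xi^y\sin(2\pi y).$$
So $\xi$ is affine in $z$ and $\psi$ is polynomial in $z$. The second equation then forces $\partial_u\psi=0$ and $\chi\xi^y=0$. The $y$-component of the first reads
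$$\partial_u\xi^y=-b'\psi_x-(1+b'^2)\psi_y.$$
On $(0,\frac18)$ this gives $\psi_y=0$. Hence $\xi^y=-b(u)\psi_x$ for all $u$. On $(\frac12,\frac58)$ this gives $\psi_x=0$, and the claim follows.

Translations in $v,x,s$ are isometries, so the $G^0$-orbits are the fibers of $(u,y)$. On the $(u,y)$-plane, $\Gamma$ acts through $\Z^2$ and $(u,y)\mapsto(u,y+b(u))$. Whenever $b(u)$ is irrational, the image of the orbit in $M$ is not closed.

\section{Lorentz dynamics}

\subsection{Stable lines}

The following is an infinitesimal form of Zeghib's approximate stability \cite{Z1}. Frances uses such lines in a similar way to produce isotropy \cite{Fr2}.

\begin{defn}
A null line $\ell\subset T_xX$ is \emph{stable} if, for each $i$, the norm $|\nabla^i\Rm|_T$ is bounded as $T$ runs along a geodesic ray of $\Hy_x$ ending at $\ell$.
\end{defn}

Decompose each tensor into eigenvectors of the boosts translating along the ray. Stability means that the components whose norms grow along the ray vanish. It is therefore a closed condition on $(x,\ell)$, defined by analytic equations.

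\begin{lmm}
\label{stable}
\
\begin{enumerate}
\item Let $x_j\to x$, and let $g_j$ be local isometries defined at $x_j$. If $(g_j)_*^{-1}T^0\in\Hy_{x_j}$ converges to a null line $\ell$, then $\ell$ is stable.
\item A stable line $\ell$ remains stable under parallel transport along a geodesic tangent to $\ell^\perp$.
\item Distinct null lines $\ell,\ell'$ at $x$ are both stable if and only if $\ell\wedge\ell'\subseteq\mf k_x$.
\end{enumerate}
\end{lmm}

\begin{Pf}
(1) Each $\nabla^i\Rm$ is bounded for the norm of $T_j=(g_j)_*^{-1}T^0$. So its growing components, for the ray from $T^0(x_j)$ through $T_j$, tend to zero.

(2) A vector $v\in\ell^\perp$ has bounded norm along a ray ending at $\ell$. So the Taylor coefficients $\nabla_v^m\nabla^i\Rm$ along the geodesic have no growing components, and analyticity applies.

(3) Both lines are stable exactly when every $\nabla^i\Rm$ is fixed by the boosts in $\ell\wedge\ell'$.
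\end{Pf}

Call $x$ \emph{reductive} if it has at least two stable lines, and let $E_x$ be their span. By (3), $\mf k_x\supseteq\Lambda^2E_x$. So the stable lines are all the null lines of $E_x$, and $SO^0(E_x)$ is cocompact in $I_x$.

Call $x$ \emph{parabolic} if it has exactly one stable line $\ell_x$. Then $I_x$ fixes $\ell_x$ and contains no boost. Being algebraic, it acts on $\ell_x$ by $\pm1$, and its group of null rotations $\exp\mf u_x$ is cocompact in it.

\begin{lmm}
\label{bounded}
The set of all local isometries defined at $x$ is bounded modulo $I_x$ in each of the following cases.
\begin{enumerate}
\item The point $x$ is reductive. In this case its orbit under local isometries is closed.
\item All points of $X$ are parabolic, and $\dim\mf u_x$ is maximal.
\end{enumerate}
\end{lmm}

\begin{Pf}
(1) Otherwise there are points $(g_j)_*^{-1}T^0\in\Hy_x$ whose distance from the subspace $\Hy(E_x)$ tends to infinity. Composing with elements of $SO^0(E_x)$, we may assume that they all have the same projection to $\Hy(E_x)$. They then accumulate at a stable line outside $E_x$, which is impossible. Closedness follows from continuity of $\kappa$ and Theorem \ref{gromov}.

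(2) The line field $\ell$ is continuous, since its graph is closed. Use frames whose first vector spans $\ell$, and let $AU\subset O(1,n-1)$ be generated by the boosts and null rotations fixing that line. Given local isometries $g_j$, compose with elements of $\Gamma$ and pass to a subsequence so that $(g_j)_*\hat x=\hat y_jp_j$, with $p_j\in AU$ and $\hat y_j\to\hat y$. If $p_j$ tends to infinity modulo $\exp\mf u_x$, then $\kappa(\hat y)$ lies in the boundary of $AU\kappa(\hat x)$. Then $\dim\mf u_y>\dim\mf u_x$, a contradiction.
\end{Pf}

\subsection{An estimate along paths}

Let $c:[0,1)\to X$ be a smooth path. Using a parallel frame along $c$, regard $\dot c(t)$ as a vector in $\R^{1,n-1}$, and $T^0(c(t))$ as a point $T(t)$ of hyperbolic space.

\begin{lmm}
\label{ode}
Suppose that $\dot c(t)$ is bounded in $\R^{1,n-1}$.
\begin{enumerate}
\item The path $T(t)$ is Lipschitz for the Euclidean metric of the ball model.
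\item If $\dot c(t)\in\ell^\perp$ for a fixed null line $\ell$, then $T(t)$ avoids a neighborhood of $\ell$ that depends only on bounds for $\dot c$ and $T(0)$.
\end{enumerate}
\end{lmm}

\begin{Pf}
Since $\nabla T^0$ is bounded, the hyperbolic speed of $T$ is $O(|\dot c|_T)$. At distance $r$ from the origin this is $O(e^r)$, which proves (1).

For (2), choose null vectors $e\in\ell$ and $e'$ with $\langle e,e'\rangle=-1$. Upper half-space coordinates $(m,b)$, with $\ell$ at infinity, are given by
$$T=b^{-1}\left(e'+m+\tfrac12(|m|^2+b^2)\,e\right),\qquad m\perp e,e',\quad b>0.$$
For bounded $v\in\ell^\perp$ we have $|v|_T=O(1+(1+|m|)/b)$. Thus $|(\dot m,\dot b)|=O(1+|m|+b)$, and $(m,b)$ stays bounded.
\end{Pf}

\section{Orbits of finite volume}
\label{section.volume}

A \emph{family} is a choice of closed connected subgroups $H_x\subseteq G_x$ with $gH_xg^{-1}=H_{gx}$. It is \emph{continuous} where the Lie algebras $\mf h_x$ have constant dimension and vary continuously. It is \emph{unipotent} if each $H_x$ is a group of null rotations about a line, possibly trivial. In that case $\Ad\,H_x$ is unipotent, so $G/H_x$ has a $G$-invariant measure. Let $v(x)$ be the volume of $\Gamma\bs G/H_x$.

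\begin{lmm}
\label{finite}
Let $H$ be a unipotent family, continuous on a nonempty open set $B_0$. Suppose that, for each $x\in B_0$, every sequence $g_j\in G$ with $g_jx\to x$ is bounded modulo $H_x$. Then $v(x)<\infty$ for almost every $x$ in some ball $B\subseteq B_0$.
\end{lmm}

\begin{Pf}
Let $X_m$ be the set of $x\in B_0$ such that every $g\in G$ with $d(x,gx)<1/m$ has $\|g_{*x}h\|\leq m$ for some $h\in H_x$. These sets are closed in $B_0$ and cover it. By Baire's theorem, one contains a small closed ball $B$. So there is a compact $C\subset G$ such that
\begin{equation}
\label{propermod}
x\in B,\ gx\in B\quad\Longrightarrow\quad g\in CH_x.
\end{equation}
Choose Haar measures on the $H_x$ continuously over $B$, and let $\mu_x$ be the resulting measures on $G/H_x$. Then
$$\mu(A)=\int_B\mu_x\{gH_x:gx\in A\}\,dx$$
is a $G$-invariant measure on $X$, carried by $GB$. Let $C'$ be the product of $C$ with a compact neighborhood of the identity. Write $|\cdot|$ for Haar measure and $\vol$ for Lorentzian volume. For $A\subseteq B$, (\ref{propermod}) gives
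$$\mu(A)\leq c\int_B|\{g\in C':gx\in A\}|\,dx\leq c\,|C'|\,\vol(A).$$
By invariance this bound holds for all $A$. Taking for $A$ a fundamental domain of $\Gamma$ gives $\int_Bv(x)\,dx<\infty$.
\end{Pf}

\begin{lmm}
\label{compact}
Let $Z\subseteq X$ be a closed $G$-invariant set on which the orbits have constant dimension, and let $y\in Z$. Suppose that $Gy$ has a $G$-invariant measure which is at least a positive constant times its $\sigma$-volume, and for which $\Gamma\bs Gy$ has finite measure. Then $\Gamma\bs G/G_y$ is compact.
\end{lmm}

\begin{Pf}
Let $z_j\in Gy$. After translating by $\Gamma$ and passing to a subsequence, $z_j\to z\in Z$. Let $\mathcal U$ be a small compact neighborhood of the identity in $G$. For large $j$, the sets $\mathcal Uz_j$ lie in a ball around $z$ that injects into $M$. Their measures are bounded below, because the orbit dimension is constant on $Z$. As the total measure is finite, some point $z_*$ lies in infinitely many of them. These $z_j$ lie in $\mathcal U^{-1}z_*$, which is compact in the topology of $G/G_y$.
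\end{Pf}

\begin{propn}
\label{nowhere}
Suppose that $G$ does not act properly. Then every point is reductive or parabolic, and every $I_x$ is noncompact. For every nonempty open $B$, the set $\{g\in G:gB\cap B\neq\emptyset\}$ is unbounded.
\end{propn}

\begin{Pf}
Since $\Gamma\bs G$ is noncompact, the derivatives $g_{*x}$ are unbounded at each $x$. So Lemma \ref{stable} (1) gives a stable line at each point.

Suppose that one of the other assertions fails. Then the trivial family satisfies the hypothesis of Lemma \ref{finite} on some open set; for compact $I_x$ we use Lemma \ref{return} and openness of that condition. So $\Gamma$ is a lattice in $G$, and $G$ is unimodular. Each $G_x$ acts properly on $\Gamma\bs G$ and preserves a finite measure, so it is compact.

Let $Z$ be the closed set where the orbit dimension is minimal. The form $-\mathrm{tr}(\nabla Y)^2$ is positive definite on $\mf g_z$. Together with Haar measure on $\mf g$, it defines a $G$-invariant density on $\mf g/\mf g_z$ that is continuous in $z\in Z$. This density is comparable to the $\sigma$-density, as $\Gamma\bs Z$ is compact. By Lemma \ref{compact}, $\Gamma\bs G$ is compact, a contradiction.
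\end{Pf}

\section{Proof of main theorem}

We first prove the following proposition.

\begin{propn}
\label{family}
There is a continuous family $H$, as in one of the cases {\bf A}, {\bf B}, {\bf C}, such that $\Gamma\bs G/H_x$ is compact for every $x$.
\end{propn}

If $G$ acts properly, take the trivial family. In the next two subsections we assume that it does not, so Proposition \ref{nowhere} applies.

\subsection{Nonproper case: some point is reductive}
\label{section.reductive}

Let $k$ be the maximum of $\dim E_x$, and let $\Omega$ be a component of the set where it is attained. Put $H_x=SO^0(E_x)$, for now a group of germs, and let $\mf r$ be the span of the $\mf h_x$, $x\in\Omega$. The germ $H_x$ fixes the totally geodesic germ $L_x=\exp E_x^\perp$ pointwise. By maximality of $k$, we have $\mf h_z=\mf h_x$ for $z\in L_x$.

\step{1}{The set where $\dim E_x=k$ is open.}

Let $y$ be in this set. If $k=2$, then $\mf k_y$ contains no nonzero null rotation. By passing to limits, the same is true at nearby points. Their isotropy is noncompact, so they are reductive.

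If $k\geq3$, it suffices to show that $E_y\subseteq\mf k\cdot y$, for then small Killing flows sweep out a neighborhood of $y$ from $L_y$. Otherwise $\mf k\cdot y\subseteq E_y^\perp$, by $H_y$-invariance. Then $\mf k$ is the sum of $\mf h_y$ and its centralizer. So Killing flows preserve $L_y$ and commute with the normal projection onto it. Let $x=\exp_yv$, with $v\in E_y$ small and timelike. A Killing field vanishing at $x$ then vanishes along the timelike geodesic from $y$ to $x$. So $I_x$ is compact, a contradiction.

\medskip
It follows that $\mf r$ is an ideal of $\mf k$. Let $\ell$ be a stable line at $x\in\Omega$, and $x'$ a nearby point on the geodesic tangent to $\ell$. By Lemma \ref{stable} (2), some boost in $\mf h_{x'}$ preserves this geodesic, and it moves $x$ along it. Hence $E_x\subseteq\mf r\cdot x$, and small flows of $\mf r$ sweep out a neighborhood of $x$ from $L_x$. So $E$ is analytic on $\Omega$, the $L_x$ form a totally geodesic foliation, and nearby $\mf h_x$ are conjugate under flows of $\mf r$.

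The second fundamental form $E\otimes E\to E^\perp$ is $H_x$-invariant. If $k\geq3$, or if $E$ is integrable, it is therefore the metric times a vector. The normal derivative of that vector along $E$ vanishes, again by invariance. By Theorem \ref{warped}, $\Omega$ is then locally a warped product $N\times_hL$ with $TN=E$. The factor $N$ has constant curvature, and $\mf r$ is its Killing algebra.

\step{2}{If $k\geq3$, then $\mf r$ is complete on $\Omega$.}

The ideas in this step are those of Carri\`ere \cite{Ca}, Klingler \cite{Kl}, and Goldman and Hirsch \cite{GH}. The warped product in case {\bf B} is stated by Zeghib (\cite{Z2} 1.2). The further assertion made there, that $M$ is complete, fails for the example in Section \ref{section.incomplete}, so we give a full proof.

It suffices to show that the leaves of $E$ are geodesically complete. By Lemma \ref{bounded} (1), each leaf projects into a compact connected submanifold $M'\subseteq M$, a component of an orbit of local isometries. By Theorem \ref{warped}, $\widetilde M'=N\times_hL'$. On $M'$ choose $T^0$ tangent to $E$; then Lemma \ref{ode} applies to $N$. Let $\dev:N\to N_0$ be a developing map to the simply connected model. A \emph{hyperplane} will mean a maximal connected, totally geodesic, lightlike hypersurface of $N_0$.

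Suppose that a geodesic $c$ of $N$ dies at time $1$. By Lemma \ref{ode} (1), $T(t)$ converges. The limit is a null line $\ell$, since $c$ has infinite length. By Lemma \ref{ode} (2), $\dot c\notin\ell^\perp$. For $t$ near $1$, choose rotations $\rho(t)$ about $T(0)$ that carry $\ell$ to the endpoint of the ray from $T(0)$ through $T(t)$. We can take $\rho$ Lipschitz, with $\rho(1)=1$. For $w\in\ell^\perp$ we have $|\rho(t)w|_{T(t)}\leq|w|_{T(0)}$. So for small $w$ the point
$$\Phi(t,w)=\exp_{c(t)}(\rho(t)w)$$
is defined for all $t<1$ near $1$, and lies within distance $1$ of $c(t)$.

The map $\dev\circ\Phi$ extends to $t\geq1$, with $\rho=1$ there. Near $(1,0)$ it differs from an invertible affine map, in a chart, by a map with small Lipschitz constant. It is therefore a local homeomorphism, and it sends $\{t=1\}$ into a hyperplane $\Pi$. Thus $\dev$ has an inverse branch on one side of $\Pi$, near the end of $\dev\circ c$, and this branch tends to infinity along $\Pi$. Consequently all geodesics close to $c$ die when their developments reach $\Pi$. We say that $c$ \emph{dies along $\Pi$}. This property determines $\Pi$ and is open in $c$. Some timelike geodesic also dies along $\Pi$, say in the future.

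In Minkowski space and in $\widetilde{AdS}^k$, every timelike geodesic crosses $\Pi$ exactly once. In $dS^k$ this holds except for at most one direction at each point. So the future unit timelike vectors of $N$ whose model geodesics cross $\Pi$ form a connected dense set $\mathcal T$, on which the crossing time is continuous. The vectors whose geodesics die along $\Pi$ in the future form an open subset of $\mathcal T$. This subset is also closed. Indeed, a limit geodesic dies no later than its crossing time, along some hyperplane, and by openness that hyperplane is $\Pi$. Hence the subset is all of $\mathcal T$. So $\dev(N)$ misses $\Pi$, and the holonomy of a finite cover of $M'$ preserves $\Pi$. We replace $M'$ by such a cover, taken oriented.

If $N_0$ is flat or anti-de Sitter, then $N_0$ and $\Pi$ are contractible. The equivariant map $\widetilde M'\to N_0$ is then equivariantly homotopic to a map into $\Pi$. Pair this homotopy with the projection to $L'$, and pull back the invariant volume form of $N_0\times_hL'$. Stokes' theorem gives $\vol(M')=0$, a contradiction.

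If $N_0$ is de Sitter, then $\Pi$ is the zero set of the linear function $f$ dual to a null vector. The field $\nabla\log|f|$ on $N$ descends to $M'$ and has constant divergence $1-k$, again a contradiction.

\step{3}{If $k=2$, then $\mf k$ is complete on $\Omega$.}

Suppose that the flow $\phi^t$ of $Y\in\mf k$ dies at time $1$ at $x\in\Omega$. Then $\|\phi^t_{*x}\|\to\infty$. Otherwise the $1$-jets of $Y$ at some points $\phi^{t_j}x$, with $t_j\to1$, would be bounded, and cocompactness of $\Gamma$ would continue the flow for a uniform time. By Lemma \ref{bounded} (1), we can label the stable lines $\ell^\pm$ so that $\phi^t_*$ expands $\ell^+$ without bound and is bounded on $(\ell^-)^\perp$. Since the orbit has unbounded speed, $Y(x)\notin(\ell^-)^\perp$.

For a small disc $D\subset(\ell^-)^\perp$, the map
$$\Phi(t,w)=\exp_{\phi^tx}(\phi^t_*w)=\phi^t(\exp_xw)$$
is defined on $[0,1)\times D$. It is a local diffeomorphism, and $\Phi(t,w)$ lies within distance $1$ of $\phi^tx$. The pulled-back metric and the line field $\ell^+$ are independent of $t$, so they extend to $\R\times D$. There $\ell^+$ is transverse to the slices. The $\ell^+$-geodesics starting just before $(1,0)$ reach $t=1$ in bounded time, so their images die in $X$. We obtain a small ball $B\subset\Omega$ on which the $\ell^+$-geodesics with unit initial velocity die, in one direction, before a fixed time.

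If some $g\in G$ exchanges the labels $\pm$ at a point of $B\cap g^{-1}B$, shrink $B$ so that the $\ell^-$-geodesics have the same property. By Proposition \ref{nowhere}, there are $g_j\to\infty$ and $x_j$ with $x_j,g_jx_j\in B$. Then $g_j$ or $g_j^{-1}$ contracts, by a factor tending to $0$, the initial vector of one of these short-lived geodesics. But a very short vector has a long-lived geodesic in both directions. This is a contradiction.

\step{4}{$\Omega=X$.}

Let $\widehat G=Isom(\Omega)$, and let $\widehat\Gamma$ be the stabilizer of $\Omega$ in $\Gamma$. By Steps 2 and 3, $H_x\subseteq\widehat G$ for $x\in\Omega$.

The space $\widehat\Gamma\bs\widehat G/H_x$ is compact. Indeed, let $g_j\in\widehat G$. After passing to a subsequence, $\gamma_jg_jx$ converges for some $\gamma_j\in\Gamma$. By Lemma \ref{bounded} (1), the limit also has $\dim E=k$. By Step 1 the sets $\gamma_j\Omega$ eventually coincide, so we may take $\gamma_j\in\widehat\Gamma$. Boundedness modulo $H_x$ now gives the claim.

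We have $\det\Ad=1$ on $H_x$. For $k\geq3$ this holds because $H_x$ is semisimple. For $k=2$ it holds because the nonzero weights of $\mf h_x$ on $\mf k$ are those of $\ell^+$ and $\ell^-$. Give each $H_x\cong SO^0(1,k-1)$ the same Haar measure. The $H_x$ are conjugate under the group they generate, on which $\det\Ad=1$. So the finite volume $v_0$ of $\widehat\Gamma\bs\widehat G/H_x$ does not depend on $x\in\Omega$.

Suppose that $x_j\in\Omega$ converges to $y\notin\Omega$. The distance $d_j$ from $T^0(x_j)$ to $\Hy(E_{x_j})$ tends to infinity, since otherwise $\dim E_y\geq k$. Let $\mathcal U$ be a small compact neighborhood of the identity in $\widehat G$. Its elements are small flows of Killing fields of $X$. So the sets $\mathcal Ux_j$ lie in a small ball around $y$, and $\mathcal UH_{x_j}/H_{x_j}$ injects into the quotient by $\widehat\Gamma$. Therefore
$$|\mathcal U|\leq v_0\cdot|H_{x_j}\cap\mathcal U^{-1}\mathcal U|.$$
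An element of this intersection moves $T^0(x_j)$ a bounded distance. It therefore moves the projection of $T^0(x_j)$ to $\Hy(E_{x_j})$ a distance $O(e^{-d_j})$. So the right side tends to $0$, a contradiction.

\medskip
Thus $H$ is a continuous family in $G$, and every $\Gamma\bs G/H_x$ is compact. The leaves of $E^\perp$ are complete because $M$ is compact. If $E$ is integrable, Theorem \ref{warped} gives $X\cong N\times_hL$. The factor $N$ is complete, since its geodesics are orbits of $\mf r$. This proves Proposition \ref{family} in case {\bf B}.

\subsection{Nonproper case: all points are parabolic}
\label{section.parabolic}

Now $\mf u_x\neq0$ for all $x$.

\step{1}{The line field $\ell$ is spanned by a Killing field.}

The space $\mf u_x$ is the kernel of the trace form on $\mf k_x$. Work in a small open set where it has constant dimension and is analytic in $x$; we shrink this set freely. There $\ell$ is analytic, and by Lemma \ref{stable} (2) it is parallel along $\ell^\perp$. So $\ell^\perp$ is tangent to a $\mf k$-invariant, totally geodesic foliation with leaves $F_t=\{u=t\}$. Each leaf induces a Riemannian metric on its local quotient by $\ell$.

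Let $\mf v_t$ be the space of Killing fields tangent to $\ell$ along $F_t$. For $x\in F_t$, an element of $\mf u_x$ induces on the quotient a Killing field with trivial $1$-jet, so it lies in $\mf v_t$. Conversely, $\mf v_t\cap\mf k_x=\mf u_x$, because $I_x$ acts on $\ell$ by $\pm1$. No nonzero Killing field vanishes on a hypersurface, so $\mf u_x$ is a hyperplane in $\mf v_t$. We have
\begin{equation}
\label{bracket}
[Z,Y](x)=\nabla_ZY(x)\qquad\mbox{for }Y\in\mf k_x.
\end{equation}
It follows that brackets of elements of $\mf v_t$ vanish along $F_t$, so $\mf v_t$ is abelian. It is normalized by every Killing field tangent to $F_t$.

Let $\mf j$ be the ideal of Killing fields tangent to all leaves, and let $\mf w_t=\mf v_t\cap\mf j$, an abelian ideal of $\mf j$. The algebra $\mf k/\mf j$ acts faithfully on the $u$-interval. By Lie's classification, after shrinking and changing $u$, it is zero or a transitive algebra of projective vector fields. The space $\mf v_t$ is spanned by null rotations at points of $F_t$, and these induce fields vanishing to second order at $t$. So $\mf w_t$ has codimension at most one in $\mf v_t$, and $\mf w_t=\mf v_t$ unless $\mf k/\mf j\cong\mf{sl}_2(\R)$. We may assume that $\dim\mf w_t$ is constant and that $\mf w_t\cdot x=\ell_x$ for all $x\in F_t$.

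Take an analytic transversal $x_t\in F_t$ and an analytic family $0\neq Y_t\in\mf u_{x_t}$. Put $\nu=\nabla Y_t(x_t)$. Differentiating $Y_t(x_t)=0$ and using (\ref{bracket}) gives
\begin{equation}
\label{derivative}
\dot Y_t(x_t)=-\nu\dot x_t,\qquad[\dot Y_t,Y_t](x_t)=-\nu^2\dot x_t\neq0.
\end{equation}

Suppose first that $\dim\mf w_t\geq2$. The sum $\mf w$ of the abelian ideals $\mf w_t$ is nilpotent, so its center meets each $\mf w_t$. Any nonzero element of $\mf w_t$ vanishing at $x_t$ belongs to a family $Y_s\in\mf w_s\cap\mf u_{x_s}$, and by (\ref{derivative}) it is not central. So the center meets $\mf w_t$ in exactly a line. Such families exist, and for $s\neq t$ close to $t$ the bracket $[Y_s,Y_t]$ is a nonzero element of the ideal $\mf w_s\cap\mf w_t$. That ideal therefore meets the center. Hence the central line of $\mf w_t$ is independent of $t$.

Suppose next that $\mf w_t=\R V_t$. Then $Y_t\notin\mf j$, and we normalize it to induce $(u-t)^2\partial_u$. The field $Z_t=[\dot Y_t,Y_t]+2Y_t$ lies in $\mf w_t$, and it is nonzero by (\ref{derivative}). Moreover,
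$$\dot Z_t(x_t)=\nu\big(\ddot Y_t(x_t)-2\dot x_t\big)\in\nu(\ell^\perp)=\ell,$$
because $du(\ddot Y_t)=2$ and $du(\dot x_t)=1$. Hence $\dot V_t(x_t)\in\ell$. The transversal was arbitrary, so $\dot V_t\in\mf w_t$. Again the line $\R V_t$ is constant.

In both cases some $V\in\mf k$ spans $\ell$ on an open set. By analyticity $V$ is null everywhere. It has no zero, since at a zero $\nabla V$ would be skew with null image, hence trivial. Stability is an analytic condition, so $\ell=\R V$ on all of $X$. Any two Killing fields spanning $\ell$ are proportional, so $G$ normalizes $\R V$.

\medskip
We now have an analytic foliation of $X$ tangent to $V^\perp$. For each leaf $F$, define $\mf v_F$ and $\mf w_F$ as above. Then $\mf v_F=\R V\oplus\mf u_x$ for every $x\in F$.

\step{2}{The interval of existence of a Killing flow is constant along each leaf.}

Compare the leafwise completeness results of \cite{HM}. Let $c:[0,1]\to F$ be a smooth path. Suppose that the flow $\phi^t$ is defined at $c(s)$ for all $t\in[0,t_0]$ and $s<1$. Apply Lemma \ref{ode} (2) to the paths $\phi^t\circ c$. The points $(\phi^t_*)^{-1}T^0\in\Hy_{c(s)}$ stay away from $\ell$, uniformly in $t$. By Lemma \ref{stable} (1), they cannot accumulate at any other null line as $s\to1$. So they are bounded, and the paths $\phi^t\circ c$ have uniformly bounded length. Hence the flow is defined at $c(1)$ on $[0,t_0]$. The set of points where it is defined on $[0,t_0]$ is also open, which proves the assertion.

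In particular, $\mf j\subseteq\mf g$, and $V$ is complete.

\step{3}{Choice of the family.}

Put $H_x=\exp(\mf u_x\cap\mf j)$. This is a unipotent family. Its Lie algebra is the kernel of a linear map depending analytically on $x$. So it has minimal dimension $d$ on an open dense set, and is analytic there. We show that either Proposition \ref{family} holds, or $H$ satisfies the hypothesis of Lemma \ref{finite} on an open subset of this set.

If $\mf k/\mf j\not\cong\mf{sl}_2(\R)$, then $\mf u_x\subseteq\mf j$ on an open set by Step 1, and Lemma \ref{return} gives the hypothesis.

Suppose that $\mf k/\mf j\cong\mf{sl}_2(\R)$. An algebra of analytic vector fields on an interval with a common zero is solvable, if finite-dimensional. So no leaf is fixed by $\mf k$, and $\dim\mf u_x$ is constant on $X$. The stabilizer of the leaf of $x$ is a Borel subalgebra $\delta(x)\in\R P^1$. The map $\delta$ is a $G$-equivariant submersion; lift it to $\tilde\delta:X\to\R$. Choose $J\in\mf k$ with $d\tilde\delta(J)=1$. By Step 2, the sum of $\tilde\delta$ and the forward existence time of $J$ is locally constant, hence constant. The same holds backward. So the flow of $J$ identifies $X$ with $F\times\Theta$ for an open interval $\Theta$, and the leaves are the fibers of $\tilde\delta$.

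If $\Theta=\R$, then every Killing field induces a complete field on the leaf space, and so is complete by Step 2. In that case $\exp\mf u_x$ is a continuous family in $G$, and Lemma \ref{bounded} (2) proves Proposition \ref{family} for it.

Otherwise the finite endpoints of $\Theta$ project to a nonempty finite $G$-invariant set $\mathcal E\subset\R P^1$. Let $\delta(x)\notin\mathcal E$ and $g_jx\to x$. By Lemma \ref{return}, $g_j=c_ju_j$ as germs, with $c_j$ bounded and $u_j\in\exp\mf u_x$. The $u_j$ act on $\R P^1$ by parabolic maps fixing $\delta(x)$. If they tended to infinity modulo $H_x$, then $u_j\mathcal E$, and hence $g_j\mathcal E=\mathcal E$, would converge to $\delta(x)$. This is impossible, so the hypothesis of Lemma \ref{finite} holds.

\medskip
We may therefore assume that $v(x)<\infty$ for almost all $x$ in a ball on which $\dim H_x=d$.

\step{4}{$\dim H_y=d$ and $v(y)<\infty$ for all $y$.}

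Syndetic hulls are used in a related way for compact plane waves in \cite{HKMZ}. The sum of the $\mf w_F$ is a nilpotent ideal of $\mf g$, so every $H_x$ lies in the nilradical $N$ of $G^0$. Let $\Lambda=\overline{\Gamma N}$ and $S=\Lambda^0$. Then $\Lambda=\Gamma S$, the group $(\Gamma\cap S)N$ is dense in $S$, and $S$ is solvable by Theorem \ref{auslander}.

Let $\widetilde S$ be the universal cover of $S$, let $\Delta$ be the preimage of $\Gamma\cap S$, and let $\widetilde N$ be the connected subgroup covering $N$. The simply connected groups $H_x$ lift to $\widetilde N$. Since $\Delta\widetilde N$ is dense and $\Ad\,\widetilde N$ is unipotent, Theorem \ref{witte} gives a syndetic hull $L$ of $\Delta$. The connected subgroup $L\widetilde N$ is closed and dense, so it equals $\widetilde S$. As $\widetilde S/\widetilde N$ is simply connected, $L\cap\widetilde N$ is connected. For every $y$, the group $\Delta$ acts properly on $\widetilde S/H_y$. Hence $L$ acts properly, and therefore freely.

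Choose a Borel section $\Sigma$ of $\Lambda\bs G$. Left Haar measure on $S\Sigma$ is the product of left Haar measure on $S$ with a measure $dg$ on $\Sigma$. Since $H_x\subseteq N\lhd G$,
\begin{equation}
\label{fubini}
v(x)=\int_\Sigma\vol\big(\Delta\bs\widetilde S/gH_xg^{-1}\big)\,dg,
\end{equation}
where $gH_xg^{-1}$ carries the Haar measure transported from $H_x$. So there is a point $z$ with $\dim H_z=d$ such that $\Delta\bs\widetilde S/H_z$ has finite volume.

Write $\mf s=\mf l\oplus\mf m\oplus\mf h_z$ for a subspace $\mf m\subseteq\mf n$, and consider
$$\Psi:(\Delta\bs L)\times\mf m\to\Delta\bs\widetilde S/H_z,\qquad(l,m)\mapsto l\exp(m).$$
Its Jacobian is independent of $l$. It is a polynomial in $m$, because $\mathrm{ad}\,m$ is nilpotent, and it is nonzero at $0$. The regular preimages of a point correspond to isolated solutions $(l',m',h)\in(L\cap\widetilde N)\times\mf m\times H_z$ of an equation $l'\exp(m')h=\exp(m)$. In exponential coordinates on $\widetilde N$ this is a polynomial system of bounded degree, so their number is bounded. Finite volume thus makes a nonzero polynomial integrable over $\mf m$. Hence $\mf m=0$, and $\dim L+d=\dim S$.

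Since $L$ acts freely on each $\widetilde S/H_y$, we get $\dim H_y\leq d$. So equality holds everywhere, the family is analytic, and $L$ is simply transitive on each $\widetilde S/H_y$.

Let $\omega_x\in\Lambda^d\mf n$ be the volume element of $\mf h_x$. The integrand in (\ref{fubini}) is now $|\lambda(\Ad(g)\omega_x)|$, where $\lambda$ is a fixed multiple of the projection $\Lambda^d\mf s\to\Lambda^d(\mf s/\mf l)\cong\R$. By analyticity, every $\omega_y$ is a linear combination of elements $\omega_x$ with $v(x)<\infty$. Therefore $v(y)<\infty$ for all $y$.

\step{5}{Compactness.}

Let $Z$ be a minimal nonempty closed $G$-invariant subset of the closed set where $\dim\mf u_x$ is maximal, and let $y\in Z$. The group $G_y/H_y$ acts properly on $\Gamma\bs G/H_y$. It multiplies the finite measure by constants, so it preserves that measure and is compact. Thus $Gy$ has an invariant measure for which $\Gamma\bs Gy$ has finite volume.

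By minimality, the orbits in $Z$ have constant dimension, and either all or none of them are tangent to $\ell^\perp$. They all contain the direction $\ell$. If none is tangent to $\ell^\perp$, they are Lorentzian, and their Lorentzian density is continuous on $Z$. If all are, then the Jacobian of $g\in G$ on $T_y(Gy)$ is comparable to its norm on $\ell_y$. That norm is bounded above and below by Lemma \ref{bounded} (2). In either case Lemma \ref{compact} applies, and $\Gamma\bs G/H_y$ is compact.

It follows that $\Lambda\bs G$ is compact. Since $\Delta\bs L$ is compact and $L$ is transitive on every $\widetilde S/H_{gx}$, the quotient $\Gamma\bs G/H_x$ is compact for every $x$. The groups $H_x$ are nontrivial because $\Gamma\bs G$ is not compact. This completes the proof of Proposition \ref{family}.

\subsection{Closed orbits}
\label{section.closed}

Let $H$ be given by Proposition \ref{family}. Fix $y$, and choose a compact $C\subset G$ whose interior $C^\circ$ satisfies $G=\Gamma C^\circ H_y$. By compactness of $C$ and continuity of $H$, we have $C\subseteq\Gamma C^\circ H_x$ for $x$ near $y$. Then $\Gamma CH_x$ is open. It is closed because $\Gamma$ acts properly on $G/H_x$, and it meets every component of $G$. So it equals $G$.

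Consequently, for each compact $B\subset X$ there is a compact $C$ with $G=\Gamma CH_x$ for all $x\in B$. Since $\Gamma$ acts properly, (\ref{propermod}) also holds after enlarging $C$.

The first property shows that $G^0\Gamma$ has finite index in $G$, and that $\Gamma_0$ is cocompact on $G^0/H_x$, uniformly for $x\in B$. The second shows that $G_x/H_x$ is compact and that the relation of lying in one $G^0$-orbit is closed. It also shows that $\gamma G^0B$ meets $G^0B$ only when $\gamma\in CG^0$, which leaves finitely many cosets of $\Gamma_0$. This proves parts (1) and (3) of Theorem \ref{mainthm}.

\subsection{Orbibundle}
\label{section.orbibundle}

Assume now that $M$ is aspherical.

\step{1}{Slices.}

Let $K_y$ be a maximal compact subgroup of the stabilizer $G^0_y$, so that $G^0_y=K_yH_y$. Let $\Sigma$ be a small $K_y$-invariant disc through $y$, complementary to $G^0y$. We claim that points of $\Sigma$ in the same $G^0$-orbit are in the same $K_y$-orbit.

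Suppose that $x_j,x_j'\in\Sigma$ tend to $y$, with $x_j'=g_jx_j$ and $g_j\in G^0$. By (\ref{propermod}) and continuity of $H$, we may multiply $g_j$ on the right by elements of $H_{x_j}$ so that a subsequence converges into $K_y$. Moving $x_j'$ by an element of $K_y$, we may assume $g_j\to1$. Let $\mf m$ be a complement to $\mf g_y$ in $\mf g$. By the implicit function theorem, $g_j=\exp(m_j)k_jh_j$, with $m_j\to0$ in $\mf m$, $k_j\in K_y$ and $h_j\in H_{x_j}$. Then $x_j'=\exp(m_j)k_jx_j$. As $\mf m\times\Sigma\to X$ is a local diffeomorphism, $m_j=0$ for large $j$. This proves the claim.

So $K_y\bs\Sigma$ is an open subset of $G^0\bs X$, and $\dim G^0x=\dim G^0y+\dim K_yx$ for $x\in\Sigma$. Let $D$ be the maximal orbit dimension, which is attained on a dense set. Then $Q=\Gamma\bs(G^0\bs X)$ has covering dimension $n-D$.

\step{2}{Every orbit is contractible and has dimension $D$.}

Let $p$ be the cohomological dimension of $\Gamma_0$ over $\F_2$. Lift a fine open cover of $Q$, of multiplicity at most $n-D+1$, to $G^0\bs X$. Its nerve $\mathcal N$ has dimension at most $n-D$, and there is a $\Gamma$-equivariant map $X\to\mathcal N$. Stabilizers of simplices contain $\Gamma_0$ with finite index. As subgroups of $\Gamma$ they have finite cohomological dimension, which is therefore $p$ (\cite{Br} VIII.2.4). The equivariant spectral sequence (\cite{Br} VII.7) gives $H^i_\Gamma(\mathcal N;\F_2)=0$ for $i>n-D+p$. The nonzero group $H^n(\Gamma;\F_2)$ injects into $H^n_\Gamma(\mathcal N;\F_2)$, because it injects into $H^n_\Gamma(X;\F_2)$. Hence $D\leq p$.

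Let $K\supseteq K_y$ be a maximal compact subgroup of $G^0$. The orbit $G^0y$ is homotopy equivalent to the closed connected manifold $K/K_y$, of dimension $q$, say. Choose an $\F_2\Gamma_0$-module $A$ with $H^p(\Gamma_0;A)\neq0$. As in Kobayashi's argument \cite{Ko}, the corner term $E_2^{p,q}=H^p(\Gamma_0;A)$ survives in the spectral sequence of the covering $G^0y\to\Gamma_0\bs G^0y$. Therefore
$$D+q\leq p+q\leq\dim G^0y\leq D.$$
So $q=0$ and $\dim G^0y=D$ for every $y$.

\step{3}{The bundle.}

Now $K_y=K$ is connected and has finite orbits on $\Sigma$, so it acts trivially there. The discs $\Sigma$ are charts for a manifold structure on $G^0\bs X$. The map $\Gamma_0\bs X\to G^0\bs X$ is a submersion, and it is proper by Section \ref{section.closed}. It is therefore a fiber bundle, with compact aspherical fiber $P=\Gamma_0\bs G^0x$. Then $X\to G^0\bs X$ is a bundle with contractible fiber and total space, so its base is contractible. Finally, trivialize the first bundle near each point, equivariantly for the finite stabilizer in $\Gamma/\Gamma_0$. This gives the orbibundle charts and completes the proof of Theorem \ref{mainthm}.

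\subsection{Corollaries}

\begin{Pf} (of Corollary \ref{semisimple})
Case {\bf C} is excluded, because $\R V$ would be an abelian ideal of $\mf g$. In case {\bf B}, the ideal $\mf r$ is semisimple. If $k=2$, then $\mf r$ lies in the ideal spanned by $\mf h_x$, its two nonzero weight lines, and their bracket. So $\dim\mf r=3$, its orbits are tangent to $E$, and $E$ is integrable.

For any $k$, then, $X\cong N\times_hL$ with $N$ and $L$ complete, and $N$ is not flat. So $\Gamma$ acts on $N$ by isometries, and $h$ descends to $M$. In particular, $h$ is bounded between positive constants. Along a geodesic, the $L$-component has bounded speed, and the $N$-component is a geodesic reparametrized at a rate proportional to $h^{-2}$. Hence $M$ is complete.
\end{Pf}

\begin{Pf} (of Corollary \ref{dense})
Every local isometry of the complete, simply connected, real-analytic manifold $X$ extends to an element of $G$ (\cite{KN} VI.6). So the orbits of the pseudogroup are the images of the $G$-orbits. These are compact by Theorem \ref{mainthm} (1), and a dense one is all of $M$.
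\end{Pf}

\end{document}
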